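\documentclass[a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rd}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
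\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Rigidity for CSS without symmetry]{Rigidity of pseudoconformal blow-up and asymptotic completeness for the self-dual Chern--Simons--Schr\"odinger equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of the self-dual Chern--Simons--Schr\"odinger equation on $\R^2$ of arbitrary size and without symmetry. We prove that a finite energy solution with blow-up rate $O((T-t)^{-1})$ is exactly pseudoconformal: at each blow-up point, the rescaled solution converges to a single Jackiw--Pi vortex. As a consequence, every solution that has data in $H^{1,1}$ and stays bounded in $H^1$ is asymptotic in $H^1$ to a free wave plus finitely many vortices with constant velocities. The shape, scale, phase and offset of each vortex are independent of time.

The conservation laws bound the speed of a vortex along its moduli space by $1/t$, which just fails to be integrable. We analyze the linear Pauli equation satisfied by the Bogomol'nyi derivative of the solution. We show that the only non-integrable part of the motion is carried by a zero resonance, and that its effect is a convergent Stieltjes integral.
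\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Self-dual Chern--Simons--Schr\"odinger equation}

We are concerned with the model of Jackiw and Pi \cite{JP},
\[
\begin{gathered}
D_t\phi=iD_jD_j\phi+i|\phi|^2\phi,\qquad F_{12}=-\tfrac12|\phi|^2,\\
F_{t1}=-\Im(\bar\phi D_2\phi),\qquad F_{t2}=\Im(\bar\phi D_1\phi).
\end{gathered}
\]
Here $\phi(t,\cdot):\R^2\to\mathbb C$, $D_\alpha=\rd_\alpha+iA_\alpha$ and $F_{\alpha\beta}=\rd_\alpha A_\beta-\rd_\beta A_\alpha$. We use the Coulomb gauge and complex notation. Put $z=x_1+ix_2$ and $\rd_\pm=\rd_1\pm i\rd_2$, and let $\cK g=\frac1{2\pi z}*g$, so that $\rd_+\cK g=g$. To $\rho=|\phi|^2$ we associate a real function $w$, defined up to a constant by $\rd_-w=\frac12\cK\rho$. Then $\Delta w=\rho/2$, $A=(\rd_2w,-\rd_1w)$, and
\[
D_\pm:=D_1\pm iD_2=\rd_\pm\pm\rd_\pm w .
\]
With $a=A_t-\rho/2$, the system becomes
\begin{equation}\tag{CSS}\label{CSS}
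\rd_t\phi+ia\phi=iD_-D_+\phi,\qquad a=-\Re\cK(\bar\phi D_+\phi).
\end{equation}
The mass $M[\phi]=\|\phi\|_2^2$ and the energy $E[\phi]=\frac12\|D_+\phi\|_2^2$ are conserved. The equation is invariant under translations, Galilean boosts, the $L^2$-scaling and the pseudoconformal transform.

Nonzero functions $Q\in H^1$ with $D_+Q=0$ are static solutions, called \emph{vortices}. By \cite[Theorem 2]{ALN}, after complex conjugation and a change of normalization, they are exactly the functions
\begin{equation}\label{vortex}
Q=\sqrt8\,\frac{P_1'P_2-P_1P_2'}{|P_1|^2+|P_2|^2},\qquad M[Q]=8\pi n,
\end{equation}
where $P_1,P_2$ are coprime polynomials in $z$ and $n=\max(\deg P_1,\deg P_2)\ge1$. Vortices of degree $n$ form a family of real dimension $4n$. For $n\geq2$, most of its directions are not generated by symmetries.

\subsection{Long-term dynamics for \eqref{CSS}}

Lim \cite{Lim} proved local well-posedness in $H^1$. The solutions are limits of smooth solutions, and they continue as long as the $H^1$-norm stays bounded. These are the solutions considered here. Small data results are found in \cite{LST,OP}.

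The dynamics of large solutions has been studied mainly for equivariant solutions $\phi=u(t,r)e^{im\theta}$. Scattering below the mass of the vortex is due to Liu and Smith \cite{LS}, and the threshold was treated by Li and Liu \cite{LL}. Blow-up solutions were constructed by Kim and Kwon \cite{KK1,KK2} for $m\ge1$, and by Kim, Kwon and Oh \cite{KKO1,KKO3} for $m=0$. The latter authors proved in \cite{KKO2} that an equivariant solution of finite energy and variance decomposes into radiation and at most one vortex, whose scale and phase may vary in time. Kim \cite{Kim} then proved that these two parameters stabilize if $m\ge1$ and the data belong to $H^{3,3}$. Correspondingly, equivariant $H^3$ blow-up with $m\geq1$ is exactly pseudoconformal.

In its classical form for Schr\"odinger equations (see \cite{Tao}), the soliton resolution conjecture asks for such a stabilization without symmetry. A bounded solution should approach a free wave plus \emph{fixed} solitons. Convergence of the parameters is an issue separate from the existence of a modulated decomposition, and it fails in some related problems \cite{GNT,CHS}. Without symmetry, modulated decompositions are known for the Calogero--Moser derivative NLS \cite{TK} and, along a sequence of times, for the energy-critical wave equation \cite{DJKM}. Resolution into fixed solitons is known for integrable models such as the Benjamin--Ono equation \cite{GGM}.

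\subsection{Main results}

Every finite energy solution that blows up at time $T$ satisfies $\|\nabla\phi(t)\|_2\gtrsim(T-t)^{-1}$; see \eqref{tight}. Our first theorem classifies the asymptotics of all solutions with this minimal rate.

\begin{thm}[Rigidity of blow-up at the pseudoconformal rate]\label{thm1}
Let $\phi$ be an $H^1$-solution of \eqref{CSS} that blows up at $T<\infty$, with
\begin{equation}\label{typeI}
\limsup_{t\to T}\,(T-t)\|\nabla\phi(t)\|_2<\infty .
\end{equation}
Then there are distinct points $x_1,\dots,x_J$ with $J\geq1$, vortices $Q_j$ with $|x|Q_j\in L^2$, and $\phi^*\in L^2$ such that, with
\[
Q_j^\sharp(t,x)=\frac1{T-t}Q_j\Big(\frac{x-x_j}{T-t}\Big),
\]
we have as $t\to T$
\[
\Big\|\phi(t)-\sum_jQ_j^\sharp(t)-\phi^*\Big\|_2+(T-t)\Big\|\nabla\Big(\phi(t)-\sum_jQ_j^\sharp(t)\Big)\Big\|_2\to0 .
\]
\end{thm}

Let $H^{1,1}=\{g\in H^1:|x|g\in L^2\}$.

\begin{thm}[Asymptotic completeness]\label{thm2}
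Let $u$ be a solution of \eqref{CSS} on $[0,\infty)$ with $u(0)\in H^{1,1}$ and $\sup_{t\ge0}\|u(t)\|_{H^1}<\infty$. Then there are $J\ge0$, distinct velocities $\xi_j\in\R^2$, vortices $Q_j\in H^{1,1}$, and $u_+\in H^1$ such that
\[
\lim_{t\to\infty}\Big\|u(t)-\sum_{j=1}^Je^{i(\frac12\xi_j\cdot x-\frac14|\xi_j|^2t)}Q_j(x-t\xi_j)-e^{it\Delta}u_+\Big\|_{H^1}=0 .
\]
\end{thm}

Vortices of degree one are multiples of $(\lambda^2+|x-x_0|^2)^{-1}$ and have infinite variance. Hence every $Q_j$ above has mass at least $16\pi$.

\begin{cor}
If $M[\phi]<16\pi$, then \eqref{typeI} fails for every $H^1$ blow-up solution, and every $H^1$-bounded solution with data in $H^{1,1}$ scatters in $H^1$.
\end{cor}

\begin{rem}[Comparison with the equivariant theory]
Theorems \ref{thm1} and \ref{thm2} extend the stabilization in \cite{Kim} from one equivariant vortex to any number of vortices of any shape. They also lower the regularity from $H^3$ and $H^{3,3}$ to $H^1$ and $H^{1,1}$. No closeness to a vortex is assumed. We know of no earlier published result like Theorem \ref{thm2} for a Schr\"odinger equation with solitons that is not known to be integrable. On the other hand, \cite{Kim} also excludes faster rates within its symmetry class, and we do not reprove that statement.
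\end{rem}

\begin{rem}[On the hypotheses]
Neither \eqref{typeI} nor the bound in Theorem \ref{thm2} can be dropped. The smooth radial solutions of \cite{KKO1} concentrate at the scale $(T-t)/|\log(T-t)|^2$, and their pseudoconformal images blow up in infinite time. We do not describe such faster regimes. The solutions constructed in \cite{KK1,KK2} satisfy \eqref{typeI}.
\end{rem}

\begin{rem}[Local version and rate]
The convergence at one blow-up point needs \eqref{typeI} only near that point, and it has the weak rate $|\log(T-t)|^{-1/2}$. See Proposition \ref{prop:conv}.
\end{rem}

\subsection{Strategy of the proof}

A pseudoconformal transform centered at a blow-up point produces a solution $v(s,y)$ with $s\to\infty$, whose local limit points are vortices. Its time derivative is controlled by $v_1=D_+v$, which is locally $O(1/s)$. This bound alone would allow $v$ to wander forever in the family \eqref{vortex}.

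\smallskip\noindent\emph{1. The Pauli equation.} The function $v_1$ solves the linear Pauli equation in the gauge field of $v$. In the equivariant setting this variable is central to \cite{KK2,KKO1,Kim}; the identity reflects the supersymmetry found in \cite{LLM}. If the concentrating mass is $4\pi N$, the Pauli operator has locally the $N-1$ zero modes $z^je^{-w}$, $j\le N-2$, of Aharonov and Casher \cite{AC}. It also has a resonance $z^{N-1}e^{-w}$ of size $|y|^{-1}$. We use these functions, built from the solution itself, in place of a modified profile.

\smallskip\noindent\emph{2. Local energy decay.} A resolvent estimate on short time intervals shows that $v_1$ is a combination of these $N$ functions, up to an integrable error.

\smallskip\noindent\emph{3. The amplitudes.} Conservation of energy bounds the resonant amplitude $\alpha$ only by $s^{-1}(\log s)^{-1/2}$. A Fourier analysis in time of the region $1\ll|y|\les\sqrt s$ improves this to $(s\log s)^{-1}$ in mean square. An adiabatic argument in the spirit of \cite{Kato} then bounds the projection of $v_1$ on the zero modes by $s^{-1}(\log s)^{-2}$.

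\smallskip\noindent\emph{4. Convergence.} The bound on $\alpha$ is still not integrable. However, $\alpha$ is essentially the derivative of the coefficient $c(s)$ of the $|y|^{-2}$ tail of $v$. As for $\mathbb{CP}^1$ lumps \cite{Ward}, this tail carries a logarithmically divergent weight, which forces $c=O((\log s)^{-1/2})$. Summation by parts finishes the proof.

\medskip\noindent\textbf{Organization of the paper.} Section \ref{s2} contains preliminaries, and Section \ref{s3} a priori bounds for $v$. Section \ref{s4} carries out steps 2 and 3. The theorems are proved in Section \ref{s5}, and the resolvent estimate in Appendix \ref{app}.

\section{Preliminaries}\label{s2}

\subsection{Notation}

We write $\ip fg=\int\bar fg$, $\jy=(1+|y|^2)^{1/2}$ and $B_R=\{|y|<R\}$. The smooth radial cutoff $\chi$ equals $1$ on $B_1$ and vanishes outside $B_2$, and $\chi_R=\chi(\cdot/R)$. We use $z$ for the complex coordinate of $y$ as well as of $x$. Let $\cA_1=B_2$, $\cA_R=\{R\le|y|\le2R\}$ for $R>1$, and
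\[
\|g\|_{p,R}=R^{-2/p}\|g\|_{L^p(\cA_R)} .
\]
Sums over radii are dyadic. Implicit constants may depend on the solution. We use freely that $\cK$ maps $L^p$ to $L^{2p/(2-p)}$ for $1<p<2$.

\subsection{Conjugation identities}

We have $D_+=e^{-w}\rd_+e^w$, $D_+^*=-D_-$, and
\begin{equation}\label{alg}
H:=-D_-D_+=-D_jD_j-\tfrac12\rho,\qquad D_+D_-=D_-D_+-\rho .
\end{equation}
Put $\phi_1=D_+\phi$ and $\nabla_t=\rd_t+ia$. From \eqref{CSS},
\begin{equation}\label{cont}
\rd_t\rho=-2\Im\rd_-(\bar\phi\phi_1),\qquad \rd_t\nabla w=-\nabla\Im\cK(\bar\phi\phi_1).
\end{equation}
Therefore $[\nabla_t,D_+]=\rd_+(\rd_tw-ia)=i\bar\phi\phi_1$. Applying $D_+$ to \eqref{CSS} and using \eqref{alg}, we obtain the Pauli equation
\begin{equation}\label{pauli}
\nabla_t\phi_1=iD_-D_+\phi_1 .
\end{equation}
For $H^1$-solutions these identities hold in distributions, by approximation. In particular
\begin{equation}\label{weak}
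\tfrac d{dt}\ip g{\phi_1}=\ip{\nabla_tg-iD_-D_+g}{\phi_1}
\end{equation}
for compactly supported $g\in C_tH^2\cap C^1_tL^2$.

Below, $\phi\in C([-1,0);H^1)$. We use only \eqref{CSS}, \eqref{pauli}, and the constancy of $\|\phi\|_2$ and $\|\phi_1\|_2$.

\subsection{Concentration points}

The argument in this subsection is of a known type; compare \cite{Ban,KKO2,TK}.

\begin{lem}
There is $\delta_0>0$ such that, for real bounded Lipschitz functions $\theta$,
\begin{gather}
\big|\|\theta\phi(t)\|_2-\|\theta\phi(t')\|_2\big|\les\|\nabla\theta\|_\infty|t-t'|,\label{lip}\\
\|\theta D\phi\|_2\les\|\theta\phi_1\|_2+\|\phi\nabla\theta\|_2\qquad\text{if }\textstyle\int_{\operatorname{supp}\theta}\rho\le\delta_0 .\label{reg}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{cont}, $|\frac d{dt}\|\theta\phi\|_2^2|\le4\|\nabla\theta\|_\infty\|\theta\phi\|_2\|\phi_1\|_2$, which gives \eqref{lip}. By \eqref{alg}, $\|D(\theta\phi)\|_2^2=\|D_+(\theta\phi)\|_2^2+\frac12\|\theta\rho\|_2^2$. Finally,
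\[
\|\theta\rho\|_2\les\|\nabla(\theta\rho)\|_1\les\delta_0^{1/2}(\|\theta D\phi\|_2+\|\phi\nabla\theta\|_2).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:conc}
There are a finite set $\Sigma=\{x_j\}$, masses $m_j>0$, and $\phi^*\in L^2$ with the following properties as $t\to0$. The measures $\rho(t)dx$ converge narrowly to $|\phi^*|^2dx+\sum m_j\delta_{x_j}$. Outside any neighborhood of $\Sigma$, $\phi(t)$ is bounded in $H^1$ and converges to $\phi^*$ in $L^2$.
\end{lem}

\begin{proof}
By \eqref{lip}, the measures are tight and converge narrowly. Let $\Sigma$ be the set of atoms of the limit with mass at least $\delta_0$. For $t$ near $0$, \eqref{reg} applies near each point outside $\Sigma$ and near infinity. Thus $D\phi$ is bounded in $L^2$ away from $\Sigma$. By the diamagnetic inequality, $\phi$ is bounded there in $L^p$ for $2\le p<\infty$. Hence $A$ is bounded there in $L^\infty$ and $a$ in $L^4_\loc$. So $\phi$ is bounded in $H^1$, and $\rd_t\phi$ in $H^{-1}_\loc$, away from $\Sigma$. The convergence follows by interpolation and tightness.
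\end{proof}

In particular, $\Sigma\ne\emptyset$ if $\phi$ blows up at $t=0$.

\section{The renormalized solution}\label{s3}

Fix a point of $\Sigma$, translate it to the origin, and call its mass $m$. Choose $r_0>0$ so that $\overline{B_{8r_0}}\cap\Sigma=\{0\}$ and $\|\phi^*\|_{L^2(B_{8r_0})}^2\le\delta_0/4$. Until the end of Section \ref{s51} we assume only that
\begin{equation}\label{hyp}
|t|\,\|\nabla\phi(t)\|_{L^2(B_{8r_0})}\les1 .
\end{equation}

\subsection{Pseudoconformal variables}

Let $s=-1/t$, and define the unitary operator $\cC_sg(y)=s^{-1}e^{i|y|^2/4s}g(y/s)$. Set $v=\cC_s\phi(t)$ and $f=\cC_s\phi_1(t)$. From now on $\rho,w,a,D_\pm$ refer to $v$, and $s$ is large. We have
\begin{equation}\label{v1}
v_1:=D_+v=\frac1s\Big(\frac i2zv+f\Big),\qquad\|f\|_2\les1 .
\end{equation}
By pseudoconformal covariance, $v$ solves \eqref{CSS} and $f$ solves the Pauli equation of $v$. Since $(\nabla_s-iD_-D_+)(zv)=-2iv_1$, the function $v_1$ solves the same equation. Thus \eqref{weak} applies to $v_1$.

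By \eqref{hyp}, $v$ is bounded in $H^1(B_{8r_0s})$. By \eqref{lip}, for $1\le R\le r_0s$,
\begin{equation}\label{tight}
\big|\|\chi_Rv\|_2-(m+\|\chi_{R/s}\phi^*\|_2^2)^{1/2}\big|\les R^{-1}.
\end{equation}
This estimate does not use \eqref{hyp}. With the Gagliardo--Nirenberg inequality, it gives the lower bound on the blow-up rate quoted in the introduction.

\begin{lem}\label{lem:quant}
Every sequence $s_n\to\infty$ has a subsequence along which $v$ converges in $L^2_\loc$ to a vortex of mass $m$. In particular, $N:=m/4\pi$ is a positive even integer. Moreover, $\|\phi^*\|_{L^2(B_r)}\les r^{9/10}$.
\end{lem}

\begin{proof}
Along a subsequence, $v\to Q\in H^1$ in $L^p_\loc$ for all $p<\infty$, and $M[Q]=m$ by \eqref{tight}. The mass outside $B_R$ contributes $O(1/R)$ to $\nabla w$ on a fixed compact set, so $\nabla w$ converges locally uniformly to the field of $Q$. By \eqref{v1}, $D_+Q=0$, and \eqref{vortex} applies.

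Next we let $t\to0$ in $D_+\phi(t)$ on $B_{8r_0}\setminus\{0\}$. We find that $(\rd_++N/\bar z+\rd_+w^*)\phi^*\in L^2$ there, where $\Delta w^*=|\phi^*|^2/2$ in $B_{8r_0}$. Being subharmonic, $w^*$ is locally bounded above. Since $N$ is an integer, $Z=(\bar z/|z|)^Ne^{w^*}\phi^*$ is well defined. It lies in $L^2$ near $0$, and so does its derivative $\rd_+Z$ taken on the punctured disc. No nonzero element of $H^{-1}(\R^2)$ is supported at a point, so $Z\in H^1$ near $0$. By the Brezis--Merle inequality \cite{BM}, $\Delta w^*\in L^1$ implies $e^{-w^*}\in L^p_\loc$ for all $p<\infty$. Hence $\phi^*\in L^{20}$ near $0$, and H\"older's inequality gives the last claim.
\end{proof}

\subsection{A priori bounds}

Define
\begin{equation}\label{Omega}
\Omega=-\frac is\cK(\bar vf)+\frac1s(z\rd_-w-N).
\end{equation}
Since $\cK(z\rho)=2z\rd_-w-M[v]/2\pi$, the function $\Omega$ differs from $-i\cK(\bar vv_1)$ by a real function of $s$. By \eqref{cont}, we may choose the additive function of $s$ in $w$ so that
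\[
\Omega=-\rd_sw+ia,\qquad\rd_+\Omega=-i\bar vv_1 .
\]
This determines $w$ up to a constant.

\begin{lem}\label{lem:apriori}
For a suitable choice of this constant, $w$ and $\nabla w$ are bounded on $B_1$, and
\begin{align}
&\|\jy v\|_{L^2(B_R)}+s\|v_1\|_{L^2(B_R)}\les1+R(R/s)^{9/10},&&1\le R\le4r_0s,\label{b1}\\
&\|v\|_{8,R}\les R^{-2}+R^{-1}(R/s)^{9/10},&&1\le R\le r_0s,\label{b2}\\
&\rd_-w=N/z+O(|y|^{-2}),&&1\le|y|\le\sqrt s,\label{b3}\\
&\|\Omega\|_{4,R}\les(sR)^{-1},&&1\le R\le\sqrt s/2,\label{b4}\\
&w=N\log|y|+O(|y|^{-1}),&&1\le|y|\le\sqrt s.\label{b5}
\end{align}
\end{lem}

Note that the right side of \eqref{b1} is $O(1)$ for $R\les s^{2/5}$, and $O(R^{1/10})$ for $R\les\sqrt s$.

\begin{proof}
Apply \eqref{lip} with $\theta=|x|\chi_{R/s}$ and $t'\to0$. With Lemma \ref{lem:quant} and \eqref{v1}, this gives \eqref{b1}.

For bounded $R$, \eqref{b2} follows from the $H^1$-bound. For large $R$, \eqref{lip} shows that the mass of $v$ in $\{R/2\le|y|\le4R\}$ is at most $\delta_0$. We apply \eqref{reg} to $\phi$ and rescale:
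\[
\|\nabla|v|\|_{L^2(\cA_R)}\les s^{-1}+R^{-1}\|v\|_{L^2(R/2\le|y|\le4R)}.
\]
Now \eqref{b2} follows from \eqref{b1} and the Sobolev inequality. It implies that $\nabla w$ is bounded on $B_{8}$.

Let $8\le|y|=4R\le\sqrt s$. In $4\pi\rd_-w=\int\rho(y')(z-z')^{-1}dy'$ we split $\rho=\chi_R^2\rho+(1-\chi_R^2)\rho$. By \eqref{tight} and \eqref{b1}, $\int\chi_R^2\rho=4\pi N+O(R^{-1})$ and $\int|y'|\chi_R^2\rho\les1$. So the first part contributes $4\pi N/z+O(R^{-2})$. By H\"older's inequality, the second is at most a multiple of
\[
\sum_{R\le r\le r_0s}r\|v\|_{8,r}^2+s^{-1}\les R^{-3}+s^{-1}\les R^{-2}.
\]
This proves \eqref{b3}, which controls the second term of \eqref{Omega}. For the first term, we use $\|\bar vf\|_1\les1$ away from $\cA_R$. Near $\cA_R$ we use $\cK:L^{4/3}\to L^4$ and \eqref{b2}. This gives \eqref{b4}.

Finally, let $\mu(s,R)$ be the mean of $w-N\log|y|$ over $\cA_R$, for $2\le R\le\sqrt s/4$. By \eqref{b3} and \eqref{b4}, $\mu$ changes by $O(1/R)$ when $R$ is increased within this range, and when $s$ is multiplied by at most $4$. Hence $\mu(4^ks,2^kR)$ converges to a constant independent of $(s,R)$, and this constant is within $O(1/R)$ of $\mu(s,R)$. Subtracting it from $w$ gives \eqref{b5}.
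\end{proof}

We introduce
\[
\Lambda=s^{2/5},\qquad\|g\|_*=\|\jy^{-1/2}g\|_{L^2(B_{2\Lambda})},\qquad\nu(s)=\|v_1\|_*+s^{-6/5}\les s^{-1}.
\]
The argument for \eqref{b4} also gives $\|\cK(\chi_\Lambda\bar vg)\|_{4,R}\les R^{-1}\|g\|_*$. The function $\Omega+i\cK(\chi_\Lambda\bar vv_1)$ is holomorphic in $B_\Lambda$, and its mean size on $\cA_{\Lambda/2}$ is $O((s\Lambda)^{-1})$. By the Cauchy formula and \eqref{b4},
\begin{equation}\label{Oref}
\begin{aligned}
&\Omega=-i\cK(\chi_\Lambda\bar vv_1)+O(s^{-7/5})&&\text{on }B_{\Lambda/4},\\
&\|\Omega\|_{4,R}\les\nu&&\text{for }1\le R\le2\Lambda .
\end{aligned}
\end{equation}

\subsection{Zero modes and the tail coefficient}

For $0\le j\le N-1$, let $e_j=z^je^{-w}$. On $B_{\sqrt s}$ we have $|e_j|\les\jy^{j-N}$ and
\begin{equation}\label{ej}
D_+e_j=0,\qquad\nabla_se_j=\Omega e_j,\qquad D_-e_j=\Big(\frac{2(j-N)}z+O(|y|^{-2})\Big)e_j,
\end{equation}
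the last for $|y|\ge1$. We define
\[
c(s,r)=\frac1{2\pi}\int_0^{2\pi}(z^{2-N}e^wv)(s,re^{i\theta})\,d\theta,\qquad c(s)=c(s,1).
\]

\begin{lem}\label{lem:c}
We have $|c(s,r)-c(s)|\les r^2/s$ for $1\le r\le\sqrt s$, and $|c(s)|\les(\log s)^{-1/2}$.
\end{lem}

\begin{proof}
The radial derivative of the circular mean of a function $g$ is the circular mean of $e^{-i\theta}\rd_+g$. By \eqref{v1},
\[
\rd_+(z^{2-N}e^we^{-i|y|^2/4s}v)=s^{-1}z^{2-N}e^we^{-i|y|^2/4s}f .
\]
We integrate in $r$, and use $\|f\|_2\les1$ and $|c(s)|\les1$ to obtain the first claim. The second follows from the first and from
\[
\int_1^\Lambda|c(s,r)|^2\frac{dr}r\les\|yv\|_{L^2(B_\Lambda)}^2\les1 .\qedhere
\]
\end{proof}

\section{Modulation analysis}\label{s4}

\subsection{Decomposition and local energy decay}

We decompose
\begin{equation}\label{dec}
v_1=\sum_{j=0}^{N-1}\alpha_j(s)e_j+\eps,\qquad\alpha:=\alpha_{N-1},
\end{equation}
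by orthogonal projection for the norm $\|\cdot\|_*$. The Gram matrix of the $e_j$ is bounded above and below, so $|\alpha_j|\les s^{-1}$.

\begin{prop}\label{prop:led}
There is $\kappa\in(0,\frac1{10})$ such that $\int_S^{2S}\|\eps\|_*^2\,ds\les S^{-1-2\kappa}$ for large $S$.
\end{prop}

The proof uses the following lemma, which is proved in Appendix \ref{app}.

\begin{lem}[Resolvent estimate]\label{lem:res}
Let $\rho_0\in C_c^\infty$ satisfy $0\le\rho_0\le C_0\jy^{-3}$, and let $H_0=-D_-^0D_+^0$ be the operator \eqref{alg} built from $\rho_0$. There is $C_1=C_1(C_0)\ge1$ such that
\[
\|\jy^{-1/4}g\|_2\le C_1(1+|\omega|^{-C_1})\|\jy^{3/4}(H_0-\omega)g\|_{H^{-1}}
\]
for all real $\omega\ne0$ and all compactly supported $g\in H^1$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:led}]
Fix a large $s_0$, and put $R=s_0^{1/(N+20)}$ and $I=\{|s-s_0|\le2R\}$.

\textbf{Step 1.} Freezing the coefficients.

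At time $s_0$, let $\tilde v=v-e^{-w}\cK(\mathbf 1_{B_{8R}}e^wv_1)$. Then
\[
\|v(s_0)-\tilde v\|_{L^8(B_{8R})}\les R^{N+1}/s_0\le R^{-19},
\]
and $e^w\tilde v$ is holomorphic in $B_{8R}$. The mean value inequality on discs of radius $\jy/2$, together with \eqref{b1} and \eqref{b5}, gives $|\tilde v|\les\jy^{-2}$ on $B_{4R}$.

On $B_{8R}$, the function $v$ is bounded in $H^1$, and $\rd_sv=iD_-v_1-iav$ is $O(1/s)$ in $H^{-1}$. By interpolation, for $s\in I$,
\[
\|v(s)-v(s_0)\|_{L^8(B_{4R})}\les(R/s_0)^{1/8}\le R^{-2}.
\]
Let $\rho_0$ be a sufficiently fine mollification of $\mathbf 1_{B_{4R}}|\tilde v|^2$. Then $\rho_0\les\jy^{-4}$ and $\|\mathbf 1_{B_{4R}}\rho(s)-\rho_0\|_4\les R^{-2}$. By \eqref{b2}, the mass outside $B_{4R}$ contributes $O(R^{-3})$ to $A$ on $B_{2R}$. If $A^0$ is the vector potential of $\rho_0$, we conclude that for $s\in I$
\begin{equation}\label{freeze}
\|A-A^0\|_{L^\infty(B_{2R})}+\|\rho-\rho_0\|_{L^4(B_{2R})}+\|a\|_{L^4(B_{2R})}\les R^{-1}.
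\end{equation}

\textbf{Step 2.} Splitting of the time frequencies.

Let $g=\eta(s)\chi_Rv_1$ with $\eta(s)=\chi(|s-s_0|/R)$. By \eqref{b1}, $\|g\|_{L^2_{s,y}}\les U:=R^{1/2}/s_0$. The Pauli equation gives
\[
(H_0-i\rd_s)g=F:=(H_0-H-a)g+\eta[H,\chi_R]v_1-i\eta'\chi_Rv_1 .
\]
We write the first-order terms in divergence form, and use \eqref{freeze} and $L^{4/3}\subset H^{-1}$. This gives $\|F\|_{L^2_sH^{-1}}\les R^{-1}U$, and hence
\[
\|\jy^{3/4}F\|_{L^2_sH^{-1}}\les R^{-1/4}U .
\]
Take the Fourier transform $\hat g(\omega)=\int e^{i\omega s}g\,ds$, so that $(H_0-\omega)\hat g=\hat F$. By elliptic regularity, $\hat g(\omega)\in H^1$. Split $g=g^{\rm hi}+g^{\rm lo}$ according to whether $|\omega|$ exceeds $\omega_0=R^{-1/(8C_1)}$. Lemma \ref{lem:res} yields
\[
\|\jy^{-1/4}g^{\rm hi}\|_{L^2_{s,y}}\les R^{-1/8}U .
\]
For $|\omega|\le\omega_0$, we use $\|D^0_+\hat g\|_2^2=\omega\|\hat g\|_2^2+\ip{\hat g}{\hat F}$ and $\|\hat g\|_{H^1}\les\|D_+^0\hat g\|_2+\|\hat g\|_2$. With \eqref{freeze}, they give
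\[
\|g^{\rm lo}\|_{L^2_{s,y}}\les U,\qquad\|D_+g^{\rm lo}\|_{L^2(I\times B_R)}\les\omega_0^{1/2}U .
\]

\textbf{Step 3.} Almost holomorphic functions.

Let $R'=\omega_0^{-1/(2N+3)}$. For a function $h$ on $B_{R'}$, write
\[
h=e^{-w}\cK(\mathbf 1_{B_{R'}}e^wD_+h)+e^{-w}\sum_{j\ge0}h_jz^j .
\]
The first term has $L^2(B_{R'})$-norm $\les R'^{N+1}\|D_+h\|_{L^2(B_{R'})}$. In the second term, $e^{-w}\sim\jy^{-N}$, and the monomials are orthogonal for radial weights. If $j\ge N$, then $|y|^j\jy^{-N}$ is nondecreasing in $|y|$, so Chebyshev's integral inequality gives
\[
\int_{B_{R'}}\jy^{-1}|y|^{2j}\jy^{-2N}\les\frac1{R'}\int_{B_{R'}}|y|^{2j}\jy^{-2N}.
\]
If $j<N$, the part of $\|e_j\|_*$ coming from $|y|\ge R'$ is $O(R'^{-1/2})$. Thus
\[
\Big\|\mathbf 1_{B_{R'}}h-\sum_{j<N}h_je_j\Big\|_*\les R'^{-1/2}\|h\|_{L^2(B_{R'})}+R'^{N+1}\|D_+h\|_{L^2(B_{R'})}.
\]
We apply this to $h=g^{\rm lo}(s)$, noting that $R'^{N+1}\omega_0^{1/2}=R'^{-1/2}$. The part of $\|v_1\|_*$ coming from $|y|\ge R'$ is $O(R'^{-1/2}/s_0)$. Altogether,
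\[
\int_{|s-s_0|\le R}\|\eps\|_*^2\,ds\les R'^{-1}Rs_0^{-2}.
\]
Since $R'$ is a fixed positive power of $s_0$, summing over such intervals proves the proposition.
\end{proof}

\subsection{The resonant amplitude}

\begin{prop}\label{prop:alpha}
For large $S$, we have $\int_S^{2S}|\alpha|^2\,ds\les S^{-1}(\log S)^{-2}$.
\end{prop}

\begin{proof}
Write $e=e_{N-1}$, so that $|e|^2=|y|^{-2}(1+O(|y|^{-1}))$ for $|y|\geq1$. Choose integers $j_0,j_1$ with $2^{j_0}\sim S^\kappa$ and $2^{j_1}\le\sqrt S/20<2^{j_1+1}$. We consider smooth radial functions $\varphi$ that are supported in $B_4$ and constant on $B_{1/2}$. We call $\varphi$ \emph{annular} if that constant is zero. For $s\in[S/2,4S]$ and $j_0\le j\le j_1$, define
\[
\varphi_j=\varphi(2^{-j}\cdot),\qquad\Gamma_j[\varphi](s)=\ip{\varphi_je}{v_1},\qquad\cL\varphi=r(\varphi'/r)'.
\]
The function $\cL\varphi$ is always annular. Only finitely many fixed $\varphi$ will be used.

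\textbf{Step 1.} Estimates for $\Gamma_j$.

We claim that
\begin{align}
&\textstyle\sum_j|\Gamma_j[\varphi]|^2\les S^{-2}\qquad\text{for annular }\varphi,\label{G1}\\
&4^j\rd_s\Gamma_j[\varphi]=i\Gamma_j[\cL\varphi]+O\big(S^{-1}(2^{-j/2}+4^{j-j_1})\big),\label{G2}\\
&|\Gamma_j[\varphi]|\les S^{-1}(1+j_1-j).\label{G3}
\end{align}

For \eqref{G1} we use \eqref{v1}. The functions $\varphi_je$ are bounded in $L^2$ and have boundedly overlapping supports, so $\sum_j|\ip{\varphi_je}f|^2\les1$. Since $\bar e=|e|^2z^{1-N}e^w$, \eqref{b1} and Lemma \ref{lem:c} give
\[
\ip{\varphi_je}{zv}=2\pi\int\varphi_j\,c(s,r)\frac{dr}r+O(2^{-j/2})=O\big((\log S)^{-1/2}+4^{j-j_1}+2^{-j/2}\big).
\]
There are $O(\log S)$ values of $j$, so \eqref{G1} follows.

For \eqref{G2} we apply \eqref{weak} with $g=\varphi_je$. By \eqref{ej},
\[
D_-D_+g=(\Delta\varphi_j)e+(\rd_+\varphi_j)D_-e=4^{-j}(\cL\varphi)_je+O_{L^2}(2^{-3j}).
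\]
Recall that $\|v_1\|_{L^2(B_r)}\les r^{1/10}/S$. With \eqref{b4}, this also gives $|\ip{\Omega g}{v_1}|\les S^{-2}$, and \eqref{G2} follows.

By \eqref{G1} and \eqref{G2}, $\Gamma_{j_1}[\chi]$ varies by $O(1/S)$ on $[S/2,4S]$. Replacing $S$ by $4S$ increases $j_1$ by one, which changes $\Gamma_{j_1}[\chi](4S)$ by $O(1/S)$. Moreover, $\Gamma_{j_1}[\chi]\to0$ as $S\to\infty$ by \eqref{b1}. Summing over $S,4S,16S,\dots$ gives $|\Gamma_{j_1}[\chi]|\les1/S$. Now \eqref{G3} follows from \eqref{G1}, because $\chi(\cdot/2)-\chi$ and $\varphi-\varphi(0)\chi$ are annular.

\textbf{Step 2.} Analysis at a fixed time frequency.

Let $\zeta(s)$ be a cutoff at scale $S$, equal to $1$ on $[S,2S]$ and supported in $[S/2,4S]$. Let $G_j[\varphi](\omega)$ be the Fourier transform of $\zeta\Gamma_j[\varphi]$, and put $G_j=G_j[\chi]$. By \eqref{G2} and \eqref{G3},
\begin{equation}\label{G4}
-4^j\omega G_j[\varphi]=G_j[\cL\varphi]+\mathcal R_j[\varphi],\qquad\|\mathcal R_j[\varphi]\|_{L^2_\omega}\les S^{-1/2}d_j,
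\end{equation}
where $d_j=2^{-j/2}+2^{j-j_1}$. Define $\cN(\omega)^2$ as the sum of $|G_{j_1}|^2$, of all $|G_j[\varphi]|^2$ with $\varphi$ annular, and of all $d_j^{-1}|\mathcal R_j[\varphi]|^2$. By Plancherel's theorem, $\|\cN\|_2\les S^{-1/2}$.

Fix $\omega$. Let $l$ be the least integer in $[j_0,j_1]$ with $4^l|\omega|\ge1$, and let $l=j_1$ if there is none. In the first case \eqref{G4} gives $|G_l|\les\cN$, and in the second case this holds by definition. Telescoping, we get
\[
|G_j[\varphi]|\les(1+l-j)\cN\qquad\text{for }j\le l .
\]

The annular function $\beta=\chi(\cdot/2)-2\chi+\chi(2\,\cdot)$ satisfies $\int\beta\,dr/r=0$. Therefore $\beta=\cL\tilde\chi$ for an admissible $\tilde\chi$, defined by $\tilde\chi'=-r\int_r^\infty\beta\,dr'/r'$ and $\tilde\chi(4)=0$. For $j_0<j<l$ we have $4^j|\omega|\les4^{j-l}$. So \eqref{G4} with $\varphi=\tilde\chi$ gives
\[
|G_{j+1}-2G_j+G_{j-1}|\les\big(4^{j-l}(1+l-j)+2^{-j/4}+2^{(j-l)/2}\big)\cN .
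\]
We multiply by $l-j$ and sum over $j$. Since $j_12^{-j_0/4}\les1$ and $|G_l|\les\cN$, the discrete Taylor formula yields
\begin{equation}\label{G5}
|G_{j_0}+(l-j_0)(G_{j_0+1}-G_{j_0})|\les\cN .
\end{equation}

\textbf{Step 3.} Matching with the interior.

Let $b=2\pi\log2$. Then $\int\chi_{2^j}|e|^2=bj+O(1)$ and $\int(\chi_{2^{j+1}}-\chi_{2^j})|e|^2=b+O(2^{-j})$. Also $|ee_i|\les\jy^{-3}$ for $i\le N-2$. Inserting \eqref{dec}, we find
\[
\Gamma_{j_0}[\chi]=bj_0\alpha+E_0,\qquad\Gamma_{j_0+1}[\chi]-\Gamma_{j_0}[\chi]=b\alpha+E_1,
\]
where $|E_0|\les S^{-1}+S^{\kappa/2}\|\eps\|_*$ and $|E_1|\les S^{-1-\kappa}+S^{\kappa/2}\|\eps\|_*$. Hence \eqref{G5} becomes
\[
l\,|\widehat{\zeta\alpha}|\les\cN+|\widehat{\zeta E_0}|+j_1|\widehat{\zeta E_1}|.
\]
By Proposition \ref{prop:led}, the right side has $L^2$-norm $O(S^{-1/2})$. Since $l\ge j_0\gtrsim\log S$ for every $\omega$, the proposition follows.
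\end{proof}

\subsection{The zero modes}

For $0\le i,j\le N-2$, define
\[
\bp_i=\ip{\chi_\Lambda e_i}{v_1},\qquad\cG_{ij}=\ip{\chi_\Lambda e_i}{e_j},\qquad\mathbf g_i=\ip{\chi_\Lambda e_i}{e_{N-1}} .
\]
The matrix $\cG$ is bounded and uniformly positive, and $\mathbf g$ is bounded. Let
\[
\tilde e=e_{N-1}-\sum_{j\le N-2}(\cG^{-1}\mathbf g)_je_j .
\]

\begin{prop}\label{prop:zero}
We have $v_1=\alpha\tilde e+\tilde\eps$, where for large $S$
\[
\int_S^{2S}\nu\,ds\les\frac1{\log S},\qquad\int_S^{2S}\|\tilde\eps\|_*\,ds\les\frac1{(\log S)^2}.
\]
\end{prop}

\begin{proof}
Let $\alpha'=(\alpha_0,\dots,\alpha_{N-2})$ and $\delta(s)=|\alpha|+\|\eps\|_*+s^{-6/5}$. By Propositions \ref{prop:led} and \ref{prop:alpha}, $\int_S^{2S}\delta^2\les S^{-1}(\log S)^{-2}$. By \eqref{dec}, $\bp=\cG\alpha'+\alpha\mathbf g+O(\|\eps\|_*)$. Hence
\begin{equation}\label{p0}
\nu\les|\bp|+\delta,\qquad\|\tilde\eps\|_*\les|\bp|+\|\eps\|_* .
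\end{equation}
Apply \eqref{weak} with $g=\chi_\Lambda e_i$. The terms containing derivatives of the cutoff have $L^2$-norm $O(\Lambda^{-3}+s^{-1}\Lambda^{-1})=O(s^{-6/5})$. Thus
\begin{equation}\label{p1}
\rd_s\bp_i=\ip{\chi_\Lambda\Omega e_i}{v_1}+O(s^{-11/5}).
\end{equation}
Let $\mathcal B_{ij}=\ip{\chi_\Lambda\Omega e_i}{e_j}$, which is $O(1/s)$ by \eqref{b4}. Since $\rd_se_j=(\Re\Omega)e_j$, we obtain
\[
\rd_s\bp=\mathcal B\cG^{-1}\bp+O(\delta/s),\qquad\rd_s\cG=\mathcal B+\mathcal B^*+O(s^{-9/5}).
\]
The terms with $\mathcal B$ cancel in the derivative of $\bp^*\cG^{-1}\bp$, which is therefore $O(|\bp|\delta/s)$. Since $\bp\to0$, integration from infinity gives
\[
|\bp(s)|\les\int_s^\infty\frac{\delta(s')}{s'}\,ds'\les\frac1{s\log s}.
\]
By \eqref{p0}, $\int_S^{2S}\nu^2\les S^{-1}(\log S)^{-2}$, which proves the first estimate.

We now return to \eqref{p1} and use \eqref{Oref} in place of \eqref{b4}. This gives $|\rd_s\bp|\les\nu^2+s^{-11/5}$, and hence $|\bp|\les s^{-1}(\log s)^{-2}$. The second estimate follows from \eqref{p0}.
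\end{proof}

\section{Proof of the main theorems}\label{s5}

\subsection{Convergence of the renormalized solution}\label{s51}

We first identify the integral of $\alpha$.

\begin{lem}\label{lem:int}
For large $S$, we have $\int_S^{2S}\alpha\,ds=\frac i2\big(c(2S)-c(S)\big)+O(S^{-\kappa/2})$.
\end{lem}

\begin{proof}
Let $R=S^\kappa$, and fix $\varphi\in C_c^\infty(1,2)$ with $\int\varphi\,dr/r=1$. By Lemma \ref{lem:c}, the average $c_R(s)=\int\varphi(r/R)c(s,r)\,dr/r$ differs from $c(s)$ by $O(R^2/S)$. Since $\rd_s(e^wv)=e^w(iD_-v_1-\Omega v)$,
\[
\rd_sc_R=\frac1{2\pi}\int\Theta\,(iD_-v_1-\Omega v)\,dy,\qquad\Theta=\varphi(|y|/R)|y|^{-2}z^{2-N}e^w .
\]
Here $\Theta=O(1)$ and $\nabla\Theta=O(1/R)$. By \eqref{b2} and \eqref{b4}, the term with $\Omega$ is $O((SR)^{-1})$. In the other term we insert \eqref{dec}. By \eqref{ej}, $\frac1{2\pi}\int\Theta D_-e_j$ equals $-2+O(1/R)$ if $j=N-1$, and is $O(1/R)$ otherwise. Integration by parts bounds the contribution of $\eps$ by $R^{1/2}\|\eps\|_*$. Thus
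\[
\rd_sc_R=-2i\alpha+O\big((SR)^{-1}+R^{1/2}\|\eps\|_*\big).
\]
We integrate and use Proposition \ref{prop:led}.
\end{proof}

\begin{prop}\label{prop:conv}
Under \eqref{hyp}, there is a vortex $Q$ with $M[Q]=m$ and $|y|Q\in L^2$ such that $v(s)\to Q$ in $L^2_\loc$. For each $g\in C_c^\infty$, $|\ip g{v(s)-Q}|\les_g(\log s)^{-1/2}$.
\end{prop}

\begin{proof}
Fix $g\in C_c^\infty$. By \eqref{CSS}, \eqref{Oref} and $a=\Im\Omega$,
\begin{equation}\label{gv}
\rd_s\ip gv=\cM_s(v_1)+O(s^{-7/5}),
\end{equation}
where
\[
\cM_s(h)=-i\ip{D_+g}h+i\int\bar gv\,\Re\cK(\chi_\Lambda\bar vh).
\]
The functional $\cM_s$ is $\R$-linear, and $|\cM_s(h)|\les\|h\|_*$.

\textbf{Step 1.} The coefficients vary slowly.

Call a function of $s$ \emph{slow} if it is bounded and its derivative is $O(\nu)$. By \eqref{Oref}, the entries of $\cG$, $\cG^{-1}$ and $\mathbf g$ are slow. We claim that $\cM_s(\lambda e_j)$ is slow for fixed $\lambda\in\mathbb C$ and $j\le N-1$.

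For the first term of $\cM_s$, integration by parts gives
\[
\ip{D_+g}{e_j}=\int\big(z^j\rd_-\bar g+\rd_-(z^j\bar g)\big)e^{-w},
\]
which is slow by \eqref{Oref}.

The second term is $i\int X\Re\cK Y$, with $X=\bar gv$ and $Y=\lambda\chi_\Lambda\bar ve_j$. Both $X$ and $Y$ are bounded in $L^1\cap L^8$. Thus $\cK Y$ is bounded in $L^\infty$ and $\nabla\cK Y$ in $L^2$. Also $|\cK X'|\les\jy^{-1}$ for $X'\in\{X,\bar X\}$. The time derivative of this term is a linear combination of $\int\rd_sX\Re\cK Y$, of $\int\rd_sY\,\cK X'$, and of complex conjugates of the latter. We insert $\rd_sv=iD_-v_1-iav$ and $\rd_se_j=(\Re\Omega)e_j$. After integration by parts, the terms with $D_-v_1$ are pairings of $v_1$ with
\[
D_+(g\Re\cK Y)\qquad\text{and}\qquad D_+(\chi_\Lambda e_j\cK X')=e_j(\chi_\Lambda X'+\rd_+\chi_\Lambda\,\cK X').
\]
These functions are supported in $B_{2\Lambda}$ and bounded in $\jy^{-1/2}L^2$, so the pairings are $O(\|v_1\|_*)$. The other terms are at most a multiple of
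\[
\int_{B_{2\Lambda}}|\Omega||v|\jy^{-2}+s^{-1}\Lambda^{-2}\les\nu .
\]
This proves the claim. It follows that $M_1(s)=\cM_s(\tilde e)$ and $M_2(s)=\cM_s(i\tilde e)$ are slow.

\textbf{Step 2.} Summation by parts.

Let $s_k=2^k$, $c_k=c(s_k)$, and $L_k(\lambda)=M_1(s_k)\Re\lambda+M_2(s_k)\Im\lambda$. By Step 1 and Proposition \ref{prop:zero}, $M_1$ and $M_2$ vary by $O(1/k)$ on $[s_k,s_{k+1}]$. By Proposition \ref{prop:alpha}, $\int_{s_k}^{s_{k+1}}|\alpha|\les1/k$. We integrate \eqref{gv}, and use Proposition \ref{prop:zero} and Lemma \ref{lem:int}:
\[
\ip g{v(s_{k+1})-v(s_k)}=L_k\big(\tfrac i2(c_{k+1}-c_k)\big)+O(k^{-2}).
\]
Now $\|L_k\|\les1$ and $\|L_{k+1}-L_k\|\les k^{-1}$, while $|c_k|\les k^{-1/2}$ by Lemma \ref{lem:c}. Summation by parts gives, for all $k'>k$,
\[
|\ip g{v(s_{k'})-v(s_k)}|\les k^{-1/2}+\sum_{n\ge k}n^{-3/2}\les k^{-1/2}.
\]
On $[s_k,s_{k+1}]$, the function $\ip gv$ varies by $O(1/k)$. Thus $v(s)$ converges in distributions at the stated rate. Lemma \ref{lem:quant} identifies the limit as a vortex of mass $m$ and gives convergence in $L^2_\loc$. Finally, $|y|Q\in L^2$ by \eqref{b1} and Fatou's lemma.
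\end{proof}

\subsection{Asymptotic decomposition}

We write $D_+g=\rd_+g+\cT(g)$ when the gauge field is that of $g$, so $\cT(g)=\frac12\overline{\cK(|g|^2)}\,g$. Since $\cK:L^{3/2}\to L^6$,
\begin{equation}\label{T}
\|\cT(g)-\cT(h)\|_2\les(\|g\|_3+\|h\|_3)^2\|g-h\|_3 .
\end{equation}
Approximating by compactly supported functions, we see that $\cT$ is asymptotically additive in $L^2$ on finite sums of fixed $L^3$ profiles whose centers separate. The profiles may be multiplied by arbitrary phases. We also recall that $\|\nabla g\|_2=\|\rd_+g\|_2$.

\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume that $T=0$ and that $\phi$ is defined on $[-1,0)$. Apply Proposition \ref{prop:conv} at each $x_j\in\Sigma$ to obtain $Q_j$. Since $e^{i|y|^2/4s}\to1$ locally and $M[Q_j]=m_j$, Lemma \ref{lem:conc} shows that for small $r$
\[
\|\phi(t)-Q_j^\sharp(t)\|_{L^2(B(x_j,r))}^2\to\|\phi^*\|_{L^2(B(x_j,r))}^2 .
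\]
The right side tends to $0$ with $r$, and $\phi(t)\to\phi^*$ outside these balls. Hence $h:=\phi-\sum Q_j^\sharp\to\phi^*$ in $L^2$.

By \eqref{typeI}, $\|\nabla h\|_2\les|t|^{-1}$. Approximating $\phi^*$ by test functions and using the Gagliardo--Nirenberg inequality, we get $|t|^{1/3}\|h\|_3\to0$. Finally,
\[
\rd_+h=\phi_1-\cT(\phi)+\sum_j\cT(Q_j^\sharp).
\]
By \eqref{T} and asymptotic additivity, applied after rescaling by $|t|$, we have $|t|\,\|\rd_+h\|_2\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We denote the variables of $u$ by $(s,y)$. Truncating the weight in \eqref{lip} shows that $yu\in C_sL^2$ and $\|yu(s)\|_2\les1+s$. Define $\phi$ on $[-1,0)$ by $u(s)=\cC_s\phi(-1/s)$. Then $\phi\in C_tH^1$ solves \eqref{CSS}, and $\cC_s\phi_1=sD_+u-\frac i2zu$. This function solves the Pauli equation of $u$, so $\phi_1$ solves \eqref{pauli}. Its $L^2$-norm is constant by the virial identities \cite{BDS}. Moreover,
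\[
\|\nabla\phi(-1/s)\|_2=\|(s\nabla-\tfrac i2y)u\|_2\les s .
\]
Thus the preceding proof applies, with $\Sigma$ possibly empty, and $\phi-\sum Q_j^\sharp\to\phi^*$ in $L^2$.

Let $\xi_j=x_j$, let $U_j$ be the $j$-th traveling vortex in the statement, and define $u_+$ by $\hat u_+(\xi)=4\pi i\,\phi^*(2\xi)$. In $L^2$ we have
\[
\cC_sQ_j^\sharp=U_j+o(1),\qquad\cC_s\phi^*=e^{is\Delta}u_++o(1).
\]
This proves the decomposition in $L^2$.

For $t_0\le t<0$, \eqref{lip} gives $\|(|x|-R)_+\phi(t)\|_2\le\|(|x|-R)_+\phi(t_0)\|_2+C|t_0|$. Hence $x\phi(t)$ is tight in $L^2$ as $t\to0$. It follows that $u_+\in H^1$ and $z(\phi-\sum Q_j^\sharp)\to z\phi^*$ in $L^2$. Let $z_j$ be the complex coordinate of $x_j$. By \eqref{v1}, in $L^2$,
\[
D_+u=\cC_s(\tfrac i2z\phi)+o(1)=\sum_j\tfrac i2z_jU_j+\rd_+e^{is\Delta}u_++o(1).
\]
By the $L^2$ decomposition, the $H^1$-bound and the dispersion of free waves, $u-\sum U_j\to0$ in $L^3$. Therefore $\cT(u)=\sum\cT(U_j)+o(1)$. Since $\rd_+U_j=\frac i2z_jU_j-\cT(U_j)$, we conclude that $\rd_+(u-\sum U_j-e^{is\Delta}u_+)\to0$ in $L^2$.
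\end{proof}

\appendix
\section{Proof of the resolvent estimate}\label{app}

We prove Lemma \ref{lem:res} by the spherical energy method of Cardoso and Vodev \cite{CV} and Datchev \cite{Dat}; see \cite{Sha} for two dimensions. We need a version with a magnetic field and a polynomial bound at low energy. All constants depend only on $C_0$.

\textbf{Step 1.} We claim that for $k>0$ and $g\in C_c^\infty$, with $F=(H_0-k^2)g$,
\begin{equation}\label{A1}
k\|\jy^{-1/4}g\|_2\les(1+k^{-C})\|\jy^{3/4}F\|_2 .
\end{equation}
Use the coordinates $y=e^{x+i\theta}$ and $r=e^x$. Let $D_x,D_\theta$ be the covariant derivatives, so that $[D_x,D_\theta]=-ib$ with $b=r^2\rho_0/2\le C_0\operatorname{sech}x$. For a weight $\Phi(x)$, the function $U=e^\Phi g$ solves
\[
D_x^2U-2\Phi'D_xU+D_\theta^2U+(V+b)U=G,
\]
where $V=\Phi'^2-\Phi''+k^2r^2$ and $G=-e^\Phi r^2F$. With norms taken in $L^2(d\theta)$, put
\[
\cE(x)=\|D_xU\|^2+V\|U\|^2-\|D_\theta U\|^2,\qquad\bar b(x)=\sup_\theta b .
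\]
Differentiating and using the equation, we get
\[
\cE'\ge4\Phi'\|D_xU\|^2+V'\|U\|^2-2\|D_xU\|(\|G\|+\bar b\|U\|)-2\bar b\|U\|\|D_\theta U\|.
\]
If $\mu(x)>0$ and $4\Phi'-\mu\ge\frac12$, it follows that
\begin{equation}\label{A2}
\cE'-\mu\cE\ge\big(V'-\mu V-4\bar b^2-\bar b^2/\mu\big)\|U\|^2-4\|G\|^2 .
\end{equation}

Let $r_1=e^{x_1}=K\max(1,k^{-1})$. For $x\le x_1$, choose $\mu=\operatorname{sech}x$ and $\Phi'=\sigma\exp\int_{-\infty}^x\mu$. Then $\Phi''=\mu\Phi'$ and $|\Phi'''|\le2\mu\Phi'$. The bracket in \eqref{A2} is therefore at least
\[
k^2r^2+\mu(\Phi'^2-2\Phi'-5C_0^2)\ge k^2r^2,
\]
provided that $\sigma$ is large. For $x>x_1$, choose $\mu=\frac32$. Continue $\Phi'$ smoothly so that $\Phi'\geq\frac12$ everywhere and $\Phi'=\frac12$ for $x\ge x_1+1$, with bounds on $\Phi',\Phi'',\Phi'''$ depending only on $\sigma$. The bracket is then at least $\frac12k^2r^2-C(\sigma)$, which exceeds $\frac14k^2r^2$ if $K$ is large.

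Multiply \eqref{A2} by $\exp(-\int_{-\infty}^x\mu)$ and integrate. The boundary terms vanish. With $W=\exp(2\Phi-\int_{-\infty}^x\mu)$, we obtain
\[
k^2\int W|g|^2\,dy\le16\int Wr^2|F|^2\,dy .
\]
The logarithmic derivative in $x$ of $r^{1/2}W$ lies in $[0,C]$ and vanishes for $x\ge x_1+1$. After normalization,
\[
\min(1,r/3r_1)^C\le r^{1/2}W\le1 .
\]
This proves \eqref{A1} with the left norm restricted to $|y|\ge1$. The same estimate centered at $(3,0)$ covers $|y|\le1$. By density, \eqref{A1} extends to $g\in\jy^{-1}H^2$.

\textbf{Step 2.} Let $g$ be as in the lemma and $F=(H_0-\omega)g$. The coefficients of $H_0$ are bounded, so we can fix $K'$ large and set $g'=(H_0+|\omega|+K')^{-1}F$. This function decays exponentially. The energy estimate for $\jy^{3/4}g'$ gives
\[
(1+|\omega|)^{1/2}\|\jy^{3/4}g'\|_2\les\|\jy^{3/4}F\|_{H^{-1}} .
\]
Moreover, $(H_0-\omega)(g-g')=(\omega+|\omega|+K')g'$. If $\omega=k^2>0$, we apply \eqref{A1} to $g-g'$. If $\omega<0$, then $H_0\ge0$ gives $\|g-g'\|_2\le K'|\omega|^{-1}\|g'\|_2$. In both cases the lemma follows. \qed

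\end{document}
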